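\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=27truemm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Oo}{\mathrm{O}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Mg}{M^{\mathrm{Gal}}}
\newcommand{\Ma}{M^{\mathrm{aut}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
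\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Prasad conjecture for $\Sp_{2n}$ beyond generic $L$-packets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/F$ be a quadratic extension of $p$-adic fields. We solve the distinction problem for the pair $(\Sp_{2n}(E),\Sp_{2n}(F))$: for every irreducible smooth representation $\pi$ and every $i$, we compute $\dim\Ext^i_{\Sp_{2n}(F)}(\pi,\C)$ from the enhanced Langlands parameter of $\pi$. The answer is given by the weights of the direct image of the constant sheaf under the base change map. For discrete series it is the formula conjectured by Prasad. We assume neither genericity nor unitarity, and $n$ and $p$ are arbitrary.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

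\section{Introduction}
Throughout, $E/F$ is a quadratic extension of $p$-adic fields, $\sigma$ is its nontrivial automorphism, and $\eta$ is the corresponding quadratic character of $F^\times$ and of the Weil group $W_F$. Put $WD_F=W_F\times\SL_2(\C)$, $G=\Sp_{2n}(E)$ and $H=\Sp_{2n}(F)$. An irreducible smooth representation $\pi$ of $G$ is called distinguished if
\[m(\pi)=\dim\Hom_H(\pi,\C)\]
is nonzero.

For any Galois pair, Prasad \cite[Conjecture 2]{Pr} predicts the multiplicities in a generic $L$-packet from the fibre of the base change map. Among the pairs that have been treated are those attached to $\GL_n$ \cite{Ma2}, to $\SL_n$ \cite{AP}, to unitary subgroups of $\GL_n$ \cite{FLO,BP2}, and to $\mathrm{GSp}_4$ and $\mathrm{PGSp}_4$ \cite{Lu}. For symplectic groups of arbitrary rank, the closest earlier result is due to Beuzart-Plessis and Wan \cite{BW}. They prove a necessary condition for a discrete $L$-packet to be distinguished, and they compute the sum of the multiplicities over the packet when all summands of the parameter are $\sigma$-invariant. Matringe and Offen \cite{MO} treat representations induced from supercuspidal ones. Outside generic packets, the fibre of base change gives the wrong answer; Lu \cite{Lu} observes this already for the trivial representation of $\GL_2$.

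We show that the correct answer for all representations is obtained by replacing the fibre with a direct image. Let $\lambda:W_E\to\SO_{2n+1}(\C)$ be the infinitesimal parameter of $\pi$. Its centralizer $G_\lambda$ acts on the Vogan variety
\[V_\lambda=\{N\in\mathfrak{so}_{2n+1}(\C):\mathrm{Ad}\,\lambda(w)N=|w|N\text{ for all }w\}.\]
The enhanced parameter $(\phi,\epsilon)$ of $\pi$ amounts to an orbit in $V_\lambda$ with an equivariant local system. Let $\PP_\pi$ be its intersection complex. Consider the smooth variety
\[Y_\lambda=\{(\lambda',N):\ \lambda':W_F\to\SO_{2n+1}(\C),\ \lambda'|_{W_E}=\lambda,\ N\in V_{\lambda'}\}\]
and the base change map $\Phi:Y_\lambda\to V_\lambda$, $(\lambda',N)\mapsto N$. The perverse sheaf ${}^pH^j(\Phi_!\C)$ underlies a mixed Hodge module of weights $\leq j$. We write $\gr_k$ for the graded piece of weight $k$.

\begin{theorem}\label{main}
For every irreducible smooth representation $\pi$ of $\Sp_{2n}(E)$ and every $i\geq0$,
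\[\dim\Ext^i_{\Sp_{2n}(F)}(\pi,\C)=\sum_j\big[\gr_{j-i}\,{}^pH^j(\Phi_!\C):\PP_\pi\big].\]
In particular, $m(\pi)$ is the multiplicity of $\PP_\pi$ in $\bigoplus_j\gr_j\,{}^pH^j(\Phi_!\C)$.
\end{theorem}

The case of discrete series is proved first. A discrete parameter $\phi$ is a sum of distinct irreducible orthogonal representations $\tau$ of $WD_E$, and $\epsilon$ is a family of signs $\epsilon(\tau)$ with product $1$. Consider the condition
\begin{itemize}
\item[(P)] $\phi^\sigma\cong\phi$; every $\sigma$-invariant summand $\tau$ extends to an orthogonal representation of $WD_F$ and has $\epsilon(\tau)=1$; and $\epsilon(\tau^\sigma)=\epsilon(\tau)$ for the other summands.
\end{itemize}
Let $\ell(\phi)$ be the number of $\sigma$-invariant summands.

\begin{theorem}[The Prasad conjecture for discrete series]\label{disc}
A discrete series representation $\pi(\phi,\epsilon)$ of $\Sp_{2n}(E)$ is distinguished if and only if \emph{(P)} holds. Its multiplicity is then $2^{\ell(\phi)-1}$, the number of conjugacy classes of extensions of $\phi$ to $WD_F$.
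\end{theorem}

For any $\phi$, let $F(\phi)$ be the variety of parameters $\phi':WD_F\to\SO_{2n+1}(\C)$ that extend $\phi$. The centralizer $Z(\phi)$ acts on it.

\begin{corollary}\label{cor}
Let $\pi$ have enhanced parameter $(\phi,\epsilon)$.
\begin{enumerate}[(i)]
\item If the $L$-packet of $\pi$ is generic, then $\dim\Ext^i_H(\pi,\C)$ is the multiplicity of $\epsilon$ in $\bigoplus_j\gr_{j+i}H^j(F(\phi))$.
\item In general, $m(\pi)$ is at least the number of classes $\phi'\in F(\phi)/Z(\phi)$ such that the $L$-packet of $\phi'$ is generic and $\epsilon$ is trivial on $Z(\phi')$.
\end{enumerate}
\end{corollary}

Here is an outline of the proof of Theorem \ref{main}. Both sides are $\Ext$ groups of modules over one completed Hecke algebra. The first module comes from $C_c^\infty(G/H)$ and the second from $\Phi_!\C$. Each has a filtration indexed by involutions of a Weyl group. We show that such a module is determined by a short list of orders of vanishing and signs. On the Galois side these are read from Euler classes. On the automorphic side they describe the functional equations of intertwining periods attached to an arbitrary supercuspidal representation of a symplectic group. We do not compute these functional equations. The data we need are forced by relations in rank two, by known results for $\GL_n$, and by Theorem \ref{disc}. That theorem is proved by stabilizing the multiplicity formula of \cite{BP1} and using \cite{BW}.

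\begin{remark}
Matching a period with a sheaf on a space of parameters is the point of view of \cite{BZSV}. Our filtrations follow the combinatorics of the Lusztig--Vogan modules \cite{LV}. The maps $J_w$ below are algebraic versions of the intertwining periods of \cite{LR,MO}, and our use of convolution algebras and purity follows \cite{VV,Ka}. We rely on Arthur's classification \cite{Ar}, whose remaining hypotheses are addressed in \cite{AGIKMS,HD}.
\end{remark}

In \S\ref{s:hecke} we recall the Hecke algebras and the Langlands correspondence. Filtered modules are studied in \S\ref{s:filt}. The two modules to be compared are introduced in \S\ref{s:gal} and \S\ref{s:aut}. Theorem \ref{disc} is proved in \S\ref{s:disc} and Theorem \ref{main} in \S\ref{s:main}, which ends with a nongeneric example.

\section{Hecke algebras and the Langlands correspondence}\label{s:hecke}
\subsection{Notation}
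\begin{itemize}
\item $\nu$ is the absolute value, and $S_j$ is the $j$-dimensional irreducible representation of $\SL_2(\C)$.
\item Supercuspidal representations $\rho$ of $\GL_d(E)$ are identified with irreducible representations of $W_E$. The \emph{line} of $\rho$ is $\{\rho\nu^t:t\in\mathbb R\}$, and $\rho^u$ is its unitary member.
\item If $\rho^\sigma\cong\rho$, then $\rho$ has two extensions $a$ and $a\eta$ to $W_F$, called its \emph{lifts}.
\item $\rho$ is \emph{distinguished} if it is $\GL_d(F)$-distinguished, that is, conjugate-orthogonal.
\item The Whittaker datum is given by a pinning over $F$ and a character $\psi$ of $E/F$. Characters $\epsilon$ are extended to centralizers in $\Oo_{2n+1}(\C)$, trivially on $-1$.
\end{itemize}
Suppose that $\rho\cong\rho^\sigma\cong\rho^\vee$, with lift $a$. The Asai representation of $\rho$ is $\mathrm{Sym}^2a\oplus(\wedge^2a)\eta$. Hence
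\begin{equation}\label{lifts}
a^\vee\cong a\iff\text{$\rho$ is distinguished or symplectic, but not both;}
\end{equation}
otherwise $a^\vee\cong a\eta$.

\subsection{Cuspidal supports}\label{ss:supp}
We recall results of M\oe glin; see \cite{Xu,AMS}. The cuspidal support of $\pi(\phi,\epsilon)$ contains one supercuspidal representation $\pi_0=\pi(\phi_0,\epsilon_0)$ of a symplectic group. To find it, keep one copy of each orthogonal summand of odd multiplicity in $\phi$. For each $\rho$, list the summands $\rho\boxtimes S_j$ by increasing $j$. As long as possible, delete two neighbours with equal signs, or delete the first summand if its $j$ is even and its sign is $+$. Finally lower the remaining $j$ to $1,3,5,\dots$ or to $2,4,6,\dots$.

For unitary $\rho$ and real $t$, the representation $\rho\nu^t\rtimes\pi_0$ is reducible if and only if $\rho$ is self-dual and $t=\pm k_\rho$. Here $2k_\rho-1$ is the largest $j$ with $\rho\boxtimes S_j\subset\phi_0$. If there is no such $j$, then $k_\rho=0$ for orthogonal $\rho$ and $k_\rho=1/2$ for symplectic $\rho$.

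\subsection{The algebra $A$}
Let $W$ be the group of signed permutations of $\{\pm1,\dots,\pm r\}$. It acts on sequences $\rr=(\rho_1,\dots,\rho_r)$, where $\rho_{-i}=\rho_i^\vee$. It also acts on $R=\C[[x_1,\dots,x_r]]$, where $x_{-i}=-x_i$. Let $\mm$ be the maximal ideal of $R$. Fix a cuspidal support for $G$, that is, $\pi_0$ and a $W$-orbit of sequences $\rr$. Let $P_\rr$ be the corresponding standard parabolic subgroup, with Levi factor $L_\rr$.

The roots are the $x_i-x_j$ $(j\neq\pm i)$ and the $x_i$. The simple roots are the $x_i-x_{i+1}$ and $x_r$. A simple reflection is always written $s$ and its root $\alpha$. At a sequence $\rr$ we use the following terms.
\begin{itemize}
\item $x_i-x_j$ is \emph{singular} if $\rho_i\cong\rho_j$, and \emph{critical} if $\rho_i\cong\rho_j\nu$.
\item If $\rho_i$ is self-dual, $x_i$ is \emph{singular} when $k_{\rho_i}>0$ and \emph{neutral} when $k_{\rho_i}=0$.
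\item $x_i$ is \emph{critical} if $\rho_i=\rho\nu^{k_\rho}$ with $\rho$ self-dual and $k_\rho>0$.
\item A root $\beta$ is \emph{special} if it is singular or if one of $\pm\beta$ is critical.
\end{itemize}
Let $A\subset(\bigoplus_\rr\mathrm{Frac}(R)1_\rr)\rtimes W$ be the subalgebra generated by the $R1_\rr$ and the elements
\begin{equation}\label{tau}
\tau_s1_\rr=\begin{cases}\alpha^{-1}(1-s)1_\rr&\text{if $\alpha$ is singular},\\ s\alpha1_\rr&\text{if $-\alpha$ is critical},\\ s1_\rr&\text{otherwise.}\end{cases}
\end{equation}
Products of the $\tau_s$ along fixed reduced words form an $R$-basis of $A1_\rr$. If $\alpha$ is singular, then $\tau_s\alpha+\alpha\tau_s=2$. If $\pm\alpha$ is critical, then $\tau_s^2$ is $\alpha$ up to sign.

The next theorem collects results of Heiermann \cite{He}, Lusztig \cite{L1,L2} and Solleveld \cite[Theorems A, B, E]{So}. The agreement of the resulting parametrization with Arthur's is \cite[Theorem D]{AMS}. For a smooth representation $\Pi$ of $G$, let $\Pi_\rr$ be the completion at the trivial character of
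\[\Hom_{L_\rr}\big(\rho_1\otimes\dots\otimes\rho_r\otimes\pi_0\otimes\C[L_\rr/L_\rr^1],\ r_{P_\rr}\Pi\big).\]
Here $r_{P_\rr}$ is the normalized Jacquet functor and $L_\rr^1$ is generated by the compact subgroups. This is an $R$-module, with $x_i$ the exponent in $\rho_i\nu^{x_i}$. Put $\Pi_\bullet=\bigoplus_\rr\Pi_\rr$.

\begin{theorem}\label{hecke}
Let $\pi$ be irreducible with the given cuspidal support.
\begin{enumerate}[(i)]
\item The algebra $A$ acts on $\Pi_\bullet$. If the Bernstein components of $\Pi$ are finitely generated, then $\Ext^i_G(\Pi,\pi)=\Ext^i_A(\Pi_\bullet,\pi_\bullet)$. Each $s$ acts through a normalized rank one intertwining operator. When $r=1$ and $\alpha$ is neutral at $(\rho)$, it acts on $\pi_\bullet$ by $\epsilon(\rho)$.
\item The category $D^b_{G_\lambda}(V_\lambda)$ is an orthogonal sum of blocks indexed by cuspidal supports. Let $\KK=\bigoplus\KK_\rr$, where $\KK_\rr$ is parabolically induced, in the order $\rr$, from the cuspidal sheaf of $(\phi_0,\epsilon_0)$. Then $\KK$ is a semisimple complex whose summands are the simple objects of the block. The completion of $\Hom^*(\KK,\KK)$ is $A$, with the $x_i$ acting as Chern classes, and $\pi_\bullet$ is the multiplicity space of $\PP_\pi$ in $\KK$.
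\end{enumerate}
\end{theorem}

These identifications involve no essential choice, by the following lemma.

\begin{lemma}\label{aut}
An automorphism of $A$ is inner if it fixes every $R1_\rr$ pointwise and does not change the sign of any neutral reflection modulo $\mm$.
\end{lemma}
\begin{proof}
It multiplies $g\in W$ by a cocycle $c_g\in\bigoplus\mathrm{Frac}(R)^\times1_\rr$. It preserves $(R+R\tau_s)1_\rr$. So $c_s$ is a unit, and $c_s\equiv1$ modulo $\alpha$ when $\alpha$ is singular. The stabilizer of $\rr$ is generated by singular and neutral reflections, so $c$ is trivial on it modulo $\mm$. Averaging shows that $c$ is the coboundary of a unit.
\end{proof}

\section{Modules filtered by involutions}\label{s:filt}
In this section $(\phi_0,\epsilon_0)$ satisfies (P). Thus $k_{\rho^\sigma}=k_\rho$. If $\rho\cong\rho^\sigma\cong\rho^\vee$, then \S\ref{ss:supp} gives $k_\rho=1/2$ for symplectic $\rho$ and $k_\rho\in\{0,1\}$ for orthogonal $\rho$. When $k_\rho=1$, $\rho$ is distinguished.

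\subsection{Notation}
\begin{itemize}
\item An involution $w\in W$ is \emph{admissible} for $\rr$ if $\rho_{wi}\cong\rho_i^\sigma$ for all $i$, and $\rho_i$ is distinguished whenever $wi=-i$. The identity counts as an involution.
\item An index $i$ is \emph{fixed} if $wi=i$, \emph{reversed} if $wi=-i$, and \emph{paired} otherwise.
\item A root $\beta$ is \emph{imaginary} if $w\beta=\beta$, \emph{real} if $w\beta=-\beta$, and \emph{complex} otherwise. Real roots are never critical.
\item An admissible $w$ is \emph{relevant} if it has no real singular root. Then $\rho_i^\sigma\not\cong\rho_i$ for paired $i$.
\item $w$ is \emph{standard} if every simple root $\alpha$ with $w\alpha<0$ is real.
\item $\pp_w\subset R$ is generated by the $x_i-x_{wi}$, $R_w=R/\pp_w$, and $Q_w=\mathrm{Frac}(R_w)$.
\end{itemize}
Let $W_G$ be the Weyl group of $G$. An admissible $w$ defines a double coset in $W_G$ under the Weyl group of $L_\rr$. We give admissible involutions the Bruhat order and the length of these cosets. Let $L_{\rr,s}=L_{s\rr,s}$ be the Levi subgroup obtained by adjoining $\alpha$ to $L_\rr$. The \emph{$s$-cell} of $(\rr,w)$ is its double coset under the Weyl group of $L_{\rr,s}$. We use three elementary facts.
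\begin{enumerate}[(B1)]
\item The admissible involutions in the $s$-cell are among $w,sws$ if $\alpha$ is complex, and among $w,ws$ otherwise. If $w\alpha<0$, then $w$ is the largest double coset in the cell.
\item If $\pp_{w'}\subset\pp_w$, then $w'\leq w$. Indeed, $ww'$ is then a product of reflections that are real for $w$ and fix $\rr$.
\item A standard $w$ is the longest element of a standard parabolic subgroup of $W$ all of whose roots are real. Every admissible $w'\leq w$ lies in that subgroup.
\end{enumerate}

\begin{definition}
A finitely generated $A$-module $M=\bigoplus M_\rr$ is \emph{filtered} if it has $R$-submodules $M_\rr(\Omega)$, indexed by the lower sets $\Omega$ of double cosets, with the following properties. They run from $0$ to $M_\rr$ and are compatible with unions and intersections. Moreover, with $\Lambda_{\rr,w}=M_\rr(\leq w)/M_\rr(<w)$:
\begin{enumerate}[(F1)]
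\item $\Lambda_{\rr,w}$ is a free $R_w$-module for admissible $w$, and the other graded pieces vanish.
\item If $\Omega$ is a union of $s$-cells, then $\tau_sM_\rr(\Omega)\subset M_{s\rr}(\Omega)$. So each $s$-cell $D$ gives a subquotient $M(D)$ on which $\tau_s$ acts.
\item If $\alpha$ is complex and $w\alpha>0$, then $\tau_s:\Lambda_{\rr,w}\to\Lambda_{s\rr,sws}$ is bijective.
\item If $\alpha$ is neutral and imaginary for $w$, then $\Lambda_{\rr,w}$ is $\tau_s$-stable and is a direct summand of the $R$-module $M(D)$.
\end{enumerate}
\end{definition}
We omit $\rr$ when it is understood.

\subsection{The structure of a filtered module}
\begin{lemma}\label{res}
Let $\alpha$ be singular and imaginary for $w$, with $s$-cell $D$. Then $M(D)$ has no $\alpha$-torsion and $s\Lambda_w=\Lambda_w$. Moreover $\tau_s$ induces a surjection
\[\Res:\Lambda_w/\alpha\Lambda_w\longrightarrow\Lambda_{ws}\]
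whose kernel is the $(+1)$-eigenspace of $s$.
\end{lemma}
\begin{proof}
There is an exact sequence $0\to\Lambda_w\to M(D)\to\Lambda_{ws}\to0$, and $\alpha$ kills $\Lambda_{ws}$. Since $\tau_s\alpha+\alpha\tau_s=2$, any $\tau_s$-stable subquotient killed by $\alpha$ is zero. This applies to the $\alpha$-power torsion of $M(D)$, which embeds in $\Lambda_{ws}$, and to $M(D)/(\Lambda_w+\tau_s\Lambda_w)$. The rest follows from $s=1-\alpha\tau_s$.
\end{proof}

By (B2), the localization of $M_\rr$ at $\pp_w$ equals that of $M_\rr(\leq w)$. So for admissible $w$ there is a map
\[J_w:M_\rr\longrightarrow M^\sharp_{\rr,w}:=\Lambda_{\rr,w}\otimes Q_w.\]
Unless $\alpha$ is both real and singular, $s$ identifies the localizations at $\pp_w$ and $\pp_{sws}$. It respects the kernels of $J_w$ and $J_{sws}$, by (B1), (F2) and (F4). Hence it induces an isomorphism $M^\sharp_{\rr,w}\to M^\sharp_{s\rr,sws}$. If $\alpha$ is not special, the axioms show that this isomorphism preserves the lattices $\Lambda$.

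In particular $W$ acts on the sum $M^\sharp$ of the $M^\sharp_{\rr,w}$ over relevant pairs. So $A$ acts on $M^\sharp$ by \eqref{tau}, and $J=(J_w):M\to M^\sharp$ is $A$-linear.

\begin{proposition}\label{structure}
The map $J$ is injective. Its image is generated by the lattices $\Lambda_{\rr,w}$ with $w$ standard and relevant.
\end{proposition}
\begin{proof}
Suppose that $\ker J\neq0$. By (F1) it contains an element $m\in M_\rr$ whose annihilator is some $\pp_w$. The other graded pieces that survive at $\pp_w$ have smaller associated primes, so $J_w(m)\neq0$. Hence $w$ has a positive real singular root $\beta$. Choose $m$ and $\beta$ with $\beta$ of minimal height. If $\beta$ were not simple, some $s$ would lower its height. Its root $\alpha$ is not real and singular, so $sm$ or $\alpha sm$ would contradict minimality. Thus $\beta$ is simple. A multiple of $m$ then gives a nonzero $\beta$-torsion element in the corresponding $M(D)$, against Lemma \ref{res}.

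Next let $w$ be standard and relevant. By (B3), the admissible $w'\leq w$ arise from $w$ by making some reversed indices $i$, with $x_i$ neutral, fixed. We claim that
\begin{equation}\label{split}
J(M(\leq w))=\bigoplus_{w'\leq w}\Lambda_{w'}.
\end{equation}
It suffices to show that $J_{w'}(M(\leq w))\subset\Lambda_{w'}$, and this can be tested at each height one prime $\qq$ of $R_{w'}$. Every piece of $M(\leq w)$ that survives at $\qq$ is $\leq w'$, unless $\qq=(x_i)$ with $i$ reversed by $w$ and fixed by $w'$. In that case permute the indices reversed by $w$ so that $i=r$. The simple reflections used have nonspecial roots, so they preserve $M(\leq w)$ and all lattices. Now the surviving pieces are $\leq w's$, where $\alpha=x_r$, and the splitting in (F4) proves the claim.

It remains to show that these $M(\leq w)$ generate $M$. We show by induction on length that they generate $M(\leq w)$ for any admissible $w$. If $w$ is not standard, use (B1) and (F3). If $w$ is standard but not relevant, apply real nonsingular simple reflections until a real singular root becomes simple, and use the surjectivity of $\Res$.
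\end{proof}

\begin{lemma}\label{sign}
Let $w$ be relevant. Let $\alpha$ be a simple singular complex root involving only paired indices, and suppose that $\beta=w\alpha$ is positive. Then $g=s_\alpha s_\beta$ acts by $-1$ on the fibre of $\Lambda_w$ at the prime $\qq=(\pp_w,\alpha)$.
\end{lemma}
\begin{proof}
The roots $\alpha$ and $\beta$ are orthogonal, and $\pm\alpha,\pm\beta$ are the only special roots in $\qq$. As no critical root lies in $\qq$, the elements of $W$ are invertible operators between the localizations at the conjugates of $\qq$. Conjugating $\beta$ to a simple root, we see that $\partial=\beta^{-1}(1-s_\beta)$ acts on $M_\qq$.

The pieces that survive at $\qq$ are $w$, $sws$, and their products with neutral real reflections. So $M_\qq=M(\leq sws)_\qq$. Take $m\in M(\leq w)$, with image $\bar m\in\Lambda_w$. Then
\[J_{sws}(\tau_s\partial m)=-(\alpha\beta)^{-1}s(\bar m+g\bar m)\]
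lies in the localization of $\Lambda_{sws}=\alpha^{-1}s\Lambda_w$. Since $\beta=-\alpha$ in $R_{sws}$, the element $\bar m+g\bar m$ is divisible by $\alpha$.
\end{proof}

\subsection{An explicit module}
For each $\sigma$-invariant $\rho$ with $k_\rho=1$, choose a lift $b_\rho$. Let $\Xi$ be the $W$-set of triples $\xi=(\rr,w,(a_i))$, where $w$ is relevant and $a_i$ is a lift of $\rho_i$ for each fixed $i$, with $a_{-i}=a_i^\vee$. We call the $a_i$ \emph{labels}. A special imaginary root is \emph{compact} in the following cases, and \emph{noncompact} otherwise:
\begin{itemize}
\item $x_i-x_j$ with $i,j$ fixed and $a_i^u\cong a_j^u$;
\item $x_i+x_{wi}$ with $i$ paired and $\rho_i^u$ not distinguished;
\item $x_i$ with $k_\rho=1$ and $a_i^u\cong b_\rho$, or with $k_\rho=1/2$ and $a_i^u$ self-dual, where $\rho=\rho_i^u$.
\end{itemize}
Let $e_\xi\in R_w$ be the product of the following roots $\beta$:
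\begin{itemize}
\item each positive noncompact $\beta$ that is singular or critical;
\item one $\beta$ from each pair $\{\beta,w\beta\}$ of complex singular roots that are both positive;
\item one $\beta$ from each pair $\{\beta,w\beta\}$ of complex critical roots that are not both negative.
\end{itemize}
The group $W$ acts on $\bigoplus_{\xi}Q_w$ by permutation of the summands and of the variables, so $A$ acts by \eqref{tau}. Let $\EE_b$ be the submodule generated by the $e_\xi$ with $w$ standard, each placed in the summand $\xi$. Twisting the labels on one line by $\eta$ shows that $\EE=\EE_b$ does not depend on $b$, up to isomorphism.

We may also use as generators all $e_\xi$ such that $w\beta>0$ for every positive special complex root $\beta$. Indeed, these $\xi$ are joined to standard ones by simple reflections with nonspecial roots. Consequently, if the lines are divided into sets stable under $\sigma$ and duality, then $A$ is Morita equivalent to the completed tensor product of the corresponding algebras, and $\EE$ factors accordingly.

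\begin{proposition}\label{recog}
Let $M$ be filtered. Suppose that each relevant $\Lambda_{\rr,w}$ is a direct sum of free modules $\Lambda_\xi$ of rank $v$, indexed by the labels, and that $W$ permutes the $\Lambda_\xi\otimes Q_w$ as it permutes $\Xi$. Suppose also that the following hold for simple roots $\alpha$.
\begin{enumerate}[(a)]
\item If $\alpha$ is imaginary and critical, then $s\Lambda_\xi=\Lambda_{s\xi}$ for compact $\alpha$ and $s\Lambda_\xi=\alpha\Lambda_{s\xi}$ for noncompact $\alpha$.
\item If $\alpha$ is singular and $s\xi=\xi$, then $s$ acts on $\Lambda_\xi/\alpha\Lambda_\xi$ by $+1$ for compact $\alpha$ and by $-1$ for noncompact $\alpha$.
\item If $\alpha$ is neutral and $s\xi=\xi$, then $s$ acts trivially on $\Lambda_\xi/\mm\Lambda_\xi$.
\item If $x_r$ is neutral and $wr=r-1$, then changing the signs of both $x_{r-1}$ and $x_r$ acts trivially on $\Lambda_\xi/\mm\Lambda_\xi$.
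\end{enumerate}
Then $M\cong\EE^{\oplus v}$. The same holds if the system of lattices is a direct sum of such systems, with different $b$ and total rank $v$.
\end{proposition}
\begin{proof}
A simple reflection permutes the positive roots other than $\alpha$. So $se_\xi$ and $e_{s\xi}$ differ only in the factor attached to $\alpha$. Comparing this factor with (F3), (a) and Lemma \ref{res}, we find that $W$ permutes the lattices $e_\xi^{-1}\Lambda_\xi$.

The stabilizer of $\xi$ is generated by imaginary reflections that preserve the labels, real neutral reflections, and products $s_\beta s_{w\beta}$ where $\beta$ is a singular or neutral complex root involving only paired indices. After conjugation in $W$, each generator is covered by (b), (c), (d) or Lemma \ref{sign}. In that lemma $e_\xi$ has exactly one factor in $\qq$. So the stabilizer acts trivially on $e_\xi^{-1}\Lambda_\xi$ modulo $\mm$.

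By averaging, the lattices $e_\xi^{-1}\Lambda_\xi$ have bases permuted by $W$. These bases identify $M^\sharp$ with $(\bigoplus Q_w)^{\oplus v}$ and $\Lambda_\xi$ with $(R_we_\xi)^{\oplus v}$. Now apply Proposition \ref{structure}.
\end{proof}

If the action in (d) is $-1$ for the lines of $\rho$ and $\rho^\sigma$, we get instead the \emph{sign twist} of $\EE^{\oplus v}$. This is its pullback by the automorphism of $A$ that negates the reflections in the $x_i$ with $\rho_i^u\cong\rho$.

\section{The Galois side}\label{s:gal}
Let $\Mg$ be the completion of $\Hom^*(\Phi_!\C,\KK)$. It is an $A$-module.

\subsection{Weights}
\begin{proposition}\label{weights}
The dimension of $\Ext^i_A(\Mg,\pi_\bullet)$ is the right hand side of Theorem \ref{main}.
\end{proposition}
\begin{proof}
Make $\KK$ pure of weight $0$. The orbits in $V_\lambda$ have contracting transverse slices, so the stalks and costalks of $\KK$ are pure. The equivariant cohomology of a homogeneous space is pure too. Filtering by orbits, we see that $\Hom^q(\KK,\KK)$ is pure of weight $q$. The same holds for
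\[\Hom^q(\Phi_!\C,\KK)=\bigoplus_{\lambda'}H^q_{G_{\lambda'}}(V_{\lambda'},i_{\lambda'}^!\KK),\]
where $\lambda'$ runs over the classes of extensions and $i_{\lambda'}$ is the inclusion in $V_\lambda$.

Choose a smooth equivariant compactification of $Y_\lambda$, projective over $V_\lambda$, whose boundary is a union of smooth invariant divisors with normal crossings. Let $\mathcal Q_i$ be the direct image of the constant sheaf on the disjoint union of their $i$-fold intersections. It is pure of weight $0$, and $\Phi_!\C$ is the total object of $\mathcal Q_0\to\mathcal Q_1\to\cdots$. The spectral sequences
\[\Hom^q(\mathcal Q_i,\KK)\Rightarrow\Hom^{q-i}(\Phi_!\C,\KK),\qquad{}^pH^q(\mathcal Q_i)\Rightarrow{}^pH^{q+i}(\Phi_!\C)\]
degenerate at $E_2$ by weights. Their $E_2$-terms are the weight $q$ pieces of the abutments.

The first abutment is pure, so $\Hom^*(\mathcal Q_\bullet,\KK)$ resolves $\Hom^*(\Phi_!\C,\KK)$. The terms are projective by the decomposition theorem. Homomorphisms from the $i$-th term to $\pi_\bullet$ form the multiplicity space of $\PP_\pi$ in $\bigoplus_q{}^pH^q(\mathcal Q_i)$. The second spectral sequence now gives the result.
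\end{proof}

If $\phi$ corresponds to $N\in V_\lambda$, then $F(\phi)\to\Phi^{-1}(N)$ is a homotopy equivalence. Indeed, the orbits correspond and the groups involved differ by unipotent radicals. Suppose that the orbit of $N$ is open. Restriction to this orbit and Poincar\'e duality give
\begin{equation}\label{open}
\dim\Ext^i_A(\Mg,\pi_\bullet)=\sum_j\big[\gr_{j+i}H^j(F(\phi)):\epsilon\big].
\end{equation}

\subsection{Identification of the module}
\begin{proposition}\label{galois}
If $(\phi_0,\epsilon_0)$ satisfies \emph{(P)}, then $\Mg$ is a sum of $2^{\ell(\phi_0)-1}$ copies of $\EE$. Otherwise $\Mg=0$.
\end{proposition}
\begin{proof}
The extension by zero of an irreducible local system is indecomposable, so it lies in the block of its intersection complex. Hence, if $\Mg\neq0$, the block contains some $(\phi,\epsilon)$ with $\epsilon$ occurring in $H^*(F(\phi))$. The $\sigma$-invariant central elements of $Z(\phi)$ act trivially on $F(\phi)$. So the orthogonal summands of odd multiplicity satisfy (P), and by \S\ref{ss:supp} so does $(\phi_0,\epsilon_0)$.

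Now assume (P). We allow extensions with values in $\Oo_{2n+1}(\C)$. By twisting with $\eta$, this doubles $\Mg$. Write $\lambda=\lambda_1\oplus\lambda_2$, where $\lambda_2$ consists of the constituents on the lines of those $\rho\not\cong\rho^\sigma$ that occur in $\phi_0$. All our objects are products along this decomposition, so we treat the two factors separately.

\emph{The factor $\lambda_1$.} Here the cuspidal sheaf is trivial. Let $\widetilde V_\rr$ be the variety of pairs $(\mathcal F,N)$, where $\mathcal F$ is a $\lambda_1$-stable isotropic flag with successive quotients $\rr$, and $N$ preserves $\mathcal F$. Then $\KK_\rr$ is the direct image of the constant sheaf on $\widetilde V_\rr$. For a reductive subgroup of $G_{\lambda_1}$, convolution acts on the equivariant cohomology of $\coprod\widetilde V_\rr$ by \eqref{tau}, with the natural action of $W$. The three cases of \eqref{tau} are integration along a $\mathbb P^1$, direct image from a divisor, and restriction. By Lemma \ref{aut} we may use this description of $A$.

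The module is the sum over $\lambda'$ of the $G_{\lambda'}$-equivariant Borel--Moore homology of $\{(\mathcal F,N):N\in V_{\lambda'}\}$. Fix $\gamma\in W_F\setminus W_E$ and filter by the relative position $w$ of $\mathcal F$ and $\lambda'(\gamma)\mathcal F$. The two flags have a common splitting whose summands are permuted by $\lambda'(\gamma)$ according to $w$. Hence $w$ is admissible. The orbits of pairs $(\lambda',\mathcal F)$ in position $w$ are classified by lifts of the $\rho_i$ with $i$ fixed, together with lifts $b$ of the $\sigma$-invariant summands of $\phi_0$. The stabilizers have equivariant cohomology $R_w$ after completion, and the strata are vector bundles over the orbits. This gives (F1), and (F2) is clear.

For (F3), let $\alpha$ be complex with $w\alpha>0$. If $\alpha$ is singular, the stratum of $w$ is a section of a $\mathbb P^1$-bundle and the stratum of $sws$ is its complement. Otherwise the flags of the two strata correspond bijectively. The spaces of $N$ are then equal unless $\alpha$ is critical. In that case the second is cut out in the first by the $\alpha$-coordinate, which is a nonzero linear form because $w\alpha>0$. In each case $\tau_s$ maps fundamental classes to fundamental classes. In (F4), the two strata belong to different $\lambda'$, since the multiplicities of a lift of $\rho_r$ in $\lambda'$ have different parities. So the module is filtered.

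Push a class forward to $\widetilde V_\rr$ and restrict it to a point $(\mathcal F,0)$ of the orbit indexed by $(\xi,b)$. This defines an $A$-linear map to $\bigoplus_b\bigoplus_\xi Q_w$. It sends the fundamental class of a stratum to the Euler class of its normal space. The weights of that space are, up to constants, the factors of $e_\xi$: singular roots come from the flag variety and critical roots from $N$. As $e_\xi\neq0$, this map is $J$ followed by an isomorphism. By Proposition \ref{structure} the module is $\bigoplus_b\EE_b$, and there are $2^{\ell(\phi_0)}$ choices of $b$.

\emph{The factor $\lambda_2$.} Write $\lambda_2=\mu\oplus\mu^\sigma$ with $\mu$ and $\mu^\sigma$ on disjoint sets of lines. There is one class of extensions, and $V_{\lambda'}$ is the diagonal of $V_\mu\times V_\mu$. So the module is the algebra $A_\mu$, with the second factor acting through the anti-automorphism given by Verdier duality. This anti-automorphism fixes each $R1_\rr$.

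On the other hand, $\EE$ is generated by the sum $m$ of the $e_\xi$ for which $w$ matches the two halves of $\rr$ in order. Formula \eqref{tau} gives $(1\otimes\tau_s)m=\pm(\tau_s\otimes1)m$ on each component. The elements $(g\otimes1)m$ have distinct supports. So $\EE$ is also $A_\mu$, with the second factor acting through an anti-automorphism that fixes each $R1_\rr$. There are no neutral roots here, so Lemma \ref{aut} shows that the two modules are isomorphic.
\end{proof}

\section{The automorphic side}\label{s:aut}
\subsection{The orbit filtration}
Let $X=\{x\in G:x\sigma(x)=1\}\cong G/H$ and put $\Ma=C_c^\infty(X)_\bullet$. We have $\Ext^i_H(\pi^\vee,\C)=\Ext^i_G(C_c^\infty(X),\pi)$. By \cite{MVW}, $\pi^\vee$ is conjugate to $\pi$ under an element of $\mathrm{GSp}_{2n}(F)$. The filtration below shows that $C_c^\infty(X)$ has finitely generated Bernstein components. Hence
\begin{equation}\label{ext}
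\Ext^i_H(\pi,\C)\cong\Ext^i_A(\Ma,\pi_\bullet).
\end{equation}

Let $U_0$ be the multiplicity space of $\pi_0$ in functions on its own symmetric space, and put $v=\dim U_0=m(\pi_0)$. Let $U(\rho)$ be the multiplicity space of $\rho$ in functions on nondegenerate Hermitian matrices. It has dimension $2$ if $\rho^\sigma\cong\rho$ and is zero otherwise \cite[\S6]{FLO}.

\begin{proposition}\label{mackey}
The module $\Ma$ has a filtration satisfying \emph{(F1)--(F3)}, with
\[\Lambda_{\rr,w}=R_w\otimes\bigotimes_{i>0\ \mathrm{fixed}}U(\rho_i)\otimes U_0.\]
The maps in \emph{(F3)} are scalar on the factors $U(\rho_i)$ and $U_0$. Suppose that $w$ normalizes a standard Levi subgroup $L\supset L_\rr$. Then the subquotient attached to its double coset for $L$ is the tensor product of the period modules for the $w$-orbits of factors of $L$.
\end{proposition}
\begin{proof}
Let $P_0$ be the Borel subgroup and $w_0=-1\in W_G$. For a lower set $\Omega$, the set $X\cap\bigcup_{y\in\Omega}P_0w_0yP_0$ is open and $P_\rr$-stable. The functions supported in it define $M_\rr(\Omega)$. Property (F2) holds because $\tau_s$ comes from $L_{\rr,s}$.

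Let $P$ be a standard parabolic subgroup with Levi factor $L$. Let $y$ be an involution that is minimal in its double coset, and put $L_y=L\cap yLy^{-1}$. The geometric lemma \cite{LR,Of} gives
\begin{equation}\label{geom}
r_P\,C_c^\infty(X\cap PyP)\cong\mathrm{Ind}_{L\cap yPy^{-1}}^L\,C_c^\infty(X\cap L_yy).
\end{equation}
The functors are normalized, and for a Galois pair no modulus character remains. The map is integration over unipotent orbits. A Haar measure on an $E$-vector space determines one on each of its $F$-forms, so measures can be chosen uniformly on all rational orbits. Then \eqref{geom} is transitive in $P$ up to a constant. The case $L_y=L$ is the last assertion.

For $P=P_\rr$, only those $y=w_0w$ with $L_y=L_\rr$ contribute. Then $X\cap L_\rr y$ is a product. A fixed index gives a space of Hermitian matrices, a reversed index gives $\GL_d(E)/\GL_d(F)$, a pair gives $\GL_d(E)$, and the last factor is the symmetric space for $\pi_0$. Their completed cuspidal components are $U(\rho_i)[[x_i]]$, $\C$, $\C[[x_i]]$ and $U_0$ when the admissibility conditions hold, and zero otherwise. This proves (F1).

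Finally let $\alpha$ be complex, and take $L=L_{\rr,s}$. Then \eqref{geom} is induced from the piece of the larger involution in the $s$-cell. By second adjointness, its module over the rank one algebra is freely generated by the open piece of its Jacquet module, which is the piece of the smaller involution. This is (F3). The map from the open piece to the closed piece is natural in the inducing representation, so it is a scalar times conjugation by $s$.
\end{proof}

In particular $\Ma=0$ unless $\pi_0$ is distinguished. We also get the following special case at once.

\begin{corollary}\label{pairs}
Suppose that $(\phi_0,\epsilon_0)$ satisfies \emph{(P)}, and that all $\rho_i$ lie on the lines of $\rho$ and $\rho^\sigma$, where $\rho\cong\rho^\vee\not\cong\rho^\sigma$. Then $\Ma$ is $\EE^{\oplus v}$ or, possibly when $k_\rho=0$, its sign twist.
\end{corollary}
\begin{proof}
All indices are paired, and all special or neutral roots are complex. So (F4) and (a)--(c) of Proposition \ref{recog} are empty. By Proposition \ref{mackey}, the action in (d) is a sign that depends only on $\rho$ and $\pi_0$.
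\end{proof}

\subsection{Input from general linear groups}\label{ss:gl}
Let $\alpha$ be imaginary and critical at $\rr$. The two maps $\tau_s$ between $\Lambda_{\rr,w}$ and $\Lambda_{s\rr,w}$ have product $\pm\alpha$. On a summand of rank one, $s$ therefore has \emph{order} $0$ or $1$: it maps $\Lambda_\rr$ onto $\Lambda_{s\rr}$ or onto $\alpha\Lambda_{s\rr}$. The order is $0$ exactly when the summand has the Steinberg representation of the rank one Levi subgroup as a quotient. We need two known results.

First, let $\rho^\sigma\cong\rho^\vee$. The Steinberg subrepresentation of $\rho\nu^{1/2}\times\rho\nu^{-1/2}$ is distinguished if and only if $\rho$ is not \cite{AR,Ma1}.

Second, $U(\rho)$ is a sum of two lines indexed by the lifts of $\rho$, spanned by the Bessel functionals of Feigon, Lapid and Offen. Their functional equation \cite[Theorem 12.4]{FLO} shows that the intertwining operator sends the line of $(c,c')$ to the line of $(c'\eta^{d},c\eta^{d'})$, where $d=\dim c$ and $d'=\dim c'$. The twists come from the sign in their definition of open periods. The gamma factors in that equation show that, at a critical point, the line of $(c,c')$ gives the Steinberg representation exactly when $c\eta^{d'}\cong c'\nu$.

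Accordingly, we give the lines $(c_i)$ the labels $a_i=c_i\eta^{n_i}$, where $n_i$ is the sum of the $\dim\rho_j$ over fixed $j>i$. With this convention, every simple reflection other than a sign change of a fixed index permutes the labels as in $\Xi$.

\begin{lemma}\label{typeA}
Conditions \emph{(a)} and \emph{(b)} of Proposition \ref{recog} hold for $\alpha=x_i-x_{i+1}$.
\end{lemma}
\begin{proof}
Condition (a) restates the two results above. For (b), apply Lemma \ref{res} to the rank one module. If $i$ and $i+1$ are fixed, the $(-1)$-eigenspace has rank one. It is accounted for by the exchange of $(a,a\eta)$ and $(a\eta,a)$, so $s$ acts by $+1$ on equal labels. If $wi=-(i+1)$, then $s$ acts by $-1$ exactly when $ws$ is admissible, that is, when $\rho_i$ is distinguished.
\end{proof}

\section{The Prasad conjecture for discrete series}\label{s:disc}
\subsection{Notation}
In this section parameters are sums of distinct irreducible orthogonal representations.
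\begin{itemize}
\item $\phi$ \emph{extends} if it extends to an orthogonal representation of $WD_F$.
\item A \emph{pair} is a sum $\tau\oplus\tau^\sigma$ with $\tau$ irreducible and $\tau\not\cong\tau^\sigma$.
\item For $\phi$ of odd dimension, $B(\phi)$ is the sum of the $m(\pi)$ over the packet of $\phi\otimes\det\phi$.
\item Let $\phi\neq0$ have even dimension. If $\det\phi$ is nontrivial on $F^\times$, put $B'(\phi)=0$. Otherwise the quasi-split special orthogonal group over $E$ attached to $\phi$ has two quasi-split forms over $F$ defined by quadratic spaces, with multiplicities $m_1,m_2$. Put $B'(\phi)=2\sum(m_1(\pi)+m_2(\pi))$, summed over the packet of $\phi$ modulo the outer automorphism.
\end{itemize}
By \cite[Theorems 1.6 and 1.7]{BW}, $B(\phi)=0$ unless $\phi\otimes\det\phi$ extends. By the same theorems, if $\phi$ extends and contains no pair, then
\begin{equation}\label{bw}
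B(\phi)=2^{\ell(\phi)-1},\qquad B'(\phi)=2^{\ell(\phi)}
\end{equation}
in odd and even dimension respectively. We quote the second formula only when $\phi$ has a summand of odd dimension, so that the outer automorphism plays no role.

\subsection{Stabilization}
\begin{lemma}\label{stab}
Let $\phi=\phi^-\oplus\phi^+$ be a discrete parameter of $G$, with $\phi^-\neq0$ of even dimension. Then
\[\sum_\epsilon\epsilon(\phi^-)\,m(\pi(\phi,\epsilon))=B'(\phi^-)B(\phi^+).\]
\end{lemma}
\begin{proof}
For a discrete series representation and any Galois pair, \cite{BP1} expresses the multiplicity as the integral, over the elliptic regular classes of the smaller group, of the normalized character $|D^G|^{1/2}\Theta_\pi$. Elliptic tori have volume $1$.

A stable elliptic class of $H$ is given by an algebra $K=\prod_{j\in J}K_j$ of dimension $2n$ and an element $x$ of its norm one torus $K^1$. Here each $K_j$ is a quadratic field extension of a field $K_j^0\supset F$. The rational classes in it are indexed by $c\in\prod_j(K_j^0)^\times/N(K_j^\times)$. The integral is
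\[\sum_K|\mathrm{Aut}K|^{-1}\sum_c\int_{K^1}dx.\]

By the endoscopic character identity \cite{Ar}, the normalized character of $\sum\epsilon(\phi^-)\pi(\phi,\epsilon)$ at $(x,c)$ is a sum over subsets $I$ of the set of factors of $\prod K_j^0\otimes E$. These subsets must have the dimension and discriminant of $\phi^-$. Each term is a product of two normalized stable characters and a transfer factor. The orthogonal character is summed over the two classes exchanged by the outer automorphism.

By \cite[Proposition 1.10]{Wa}, the transfer factor for our pinning is $\prod_{i\in I}\mathrm{sgn}_i(C_j)$, where $i$ lies over $j$. Here $\mathrm{sgn}_i$ is the norm residue character of the $i$-th factor of $K\otimes E$, and $C_j\in(K_j^0)^\times$ is $c_j$ times an element independent of $c$. We sum over $c$.
\begin{itemize}
\item If $K_j^0\otimes E$ is a field, then $\mathrm{sgn}_i$ is trivial on $(K_j^0)^\times$.
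\item Otherwise two indices $i$ lie over $j$, and both give the norm residue character of $K_j/K_j^0$.
\end{itemize}
So the sum vanishes unless $I$ is $\sigma$-stable, and then it equals $2^{|J|}$. Such an $I$ exists only if $\det\phi^-$ is trivial on $F^\times$. In that case the Whittaker normalizing factor $\varepsilon(1/2,\det\phi^-,\psi)$ is $1$ by \cite{FQ}.

What remains is a sum over decompositions $K=K^-\times K^+$ over $F$, with weights $2^{|J^-|}2^{|J^+|}/(|\mathrm{Aut}K^-||\mathrm{Aut}K^+|)$. It factors. The symplectic factor is $B(\phi^+)$. In the orthogonal factor, $K^-$ has one of two discriminants, and half of the $2^{|J^-|}$ values of $c$ give each quadratic space of that discriminant. By \cite{BP1} again, this factor is $B'(\phi^-)$.
\end{proof}

\subsection{Proof of Theorem \ref{disc}}
We may assume that $\phi$ extends. Since multiplicities are nonnegative, $B'(\phi^-)B(\phi^+)\leq B(\phi)$. Equality holds if and only if $\epsilon(\phi^-)=1$ for every distinguished member.

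\emph{Step 1.} If $B'(\phi^-)B(\phi^+)\neq0$, then $\phi^-$ is $\sigma$-stable. By Fourier inversion, $m(\pi(\phi,\epsilon))$ depends only on the values of $\epsilon$ on $\sigma$-stable sums.

\emph{Step 2.} The second formula of \eqref{bw} holds without the restriction on dimensions. Given $\phi^-$ as there, embed it in a parameter $\phi$ that extends, has no pair, and has two further summands $\tau,\tau'$ of odd dimension. Equality holds above for $\tau\oplus\tau'$ and for $\phi^-\oplus\tau\oplus\tau'$. So it holds for $\phi^-$, which gives the value of $B'(\phi^-)$.

\emph{Step 3.} Let $y_j=(\rho\oplus\rho^\sigma)\boxtimes S_j$ run over the pairs of $\phi$ with a given $\rho$. We claim that $\epsilon(y_j)$ is independent of $j$ for each distinguished member. By Step 1 we may change the signs on both summands of any $y_j$. So we may assume that the rule of \S\ref{ss:supp} deletes no summand $\rho\boxtimes S_j$. By Proposition \ref{mackey}, $\pi_0$ is distinguished, so $\phi_0$ is $\sigma$-invariant. Hence no summand $\rho^\sigma\boxtimes S_j$ is deleted either. The signs therefore alternate on both lines, and the claim follows.

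\emph{Step 4.} Take $\phi=\mathbf 1\oplus y\oplus y'$ with $y=y_j$ and $y'=y_{j'}$. By Steps 1 and 3, the multiplicity is zero unless $\epsilon(y)=\epsilon(y')=\pm1$, and then it is a number $m_\pm$. Four members have $\pi_0$ on $\Sp_0$, namely those with constant signs on each line. Two of them have multiplicity $m_+$ and two have $m_-$, and the sign twist permutes the four. Corollary \ref{pairs}, Proposition \ref{galois} and \eqref{open} show that their multiplicities add up to $2$. So $m_++m_-=1$, and Lemma \ref{stab} gives
\[B'(y\oplus y')=4,\qquad B'(y)B(\mathbf 1\oplus y')=4(m_+-m_-)\neq0.\]
Thus $B'(y)$ is a positive even integer for every pair $y$. Twists of pairs by $\sigma$-invariant quadratic characters are pairs. Hence
\begin{equation}\label{lower}
B(\phi_1\oplus y)\geq2B(\phi_1)
\end{equation}
for every $\phi_1$ of odd dimension that extends and does not contain $y$. In particular $B(\mathbf 1\oplus y')\geq2$, and so $B'(y)=2$.

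\emph{Step 5.} Given $\phi_1$ and $y$, choose a further pair $y'$ on the same lines as $y$. By Steps 3 and 4, $B(\phi_1\oplus y\oplus y')=4B(\phi_1)$. So \eqref{lower} is an equality. If $\phi$ has $t$ pairs, it follows that $B(\phi)=2^{\ell(\phi)+t-1}$.

Now $B'(\phi^-)B(\phi^+)=B(\phi)$ whenever $\phi^-$ is a pair or a sum of invariant summands of even total dimension. Thus every distinguished member satisfies (P). There are $2^t$ characters satisfying (P), and by Step 1 they have the same multiplicity. That multiplicity is $2^{\ell(\phi)-1}$. \qed

\section{Proof of Theorem \ref{main}}\label{s:main}
If $(\phi_0,\epsilon_0)$ does not satisfy (P), then $\Ma=0=\Mg$. So assume (P). Then $v=2^{\ell(\phi_0)-1}$ by Theorem \ref{disc}. We must check (F4), and the hypotheses of Proposition \ref{recog} for the root $x_r$. By Proposition \ref{mackey} these concern only the last one or two indices. When $r=2$ we write $s_1,s_2$ for the reflections in $x_1-x_2$ and $x_2$.

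\subsection{Neutral roots}
\begin{lemma}\label{neutral}
The module $\Ma$ satisfies \emph{(F4)} and conditions \emph{(c)} and \emph{(d)}.
\end{lemma}
\begin{proof}
Let $k_\rho=0$, and suppose first that $\rho^\sigma\cong\rho$. If $\rho$ is not distinguished, its index cannot be reversed and its lifts are not self-dual, so there is nothing to prove. Otherwise the module $M^1$ for $\rr=(\rho)$ is an extension
\[0\longrightarrow\Lambda=(U(\rho)\otimes U_0)[[x]]\longrightarrow M^1\longrightarrow U_0\longrightarrow0.\]

Let $\pi$ have parameter $\phi_0\oplus\rho\boxtimes(S_1\oplus S_3)$, with both new signs $+$. Then $\pi_\bullet$ is one-dimensional, supported at $\rr=(\rho\nu,\rho)$, and $s_2$ acts on it trivially. For this $\rr$ we have $\Ma_\rr=U(\rho\nu)[[x_1]]\,\widehat\otimes\,M^1$. So $\Hom_A(\Ma,\pi_\bullet)$ is a space of $s_2$-invariant linear forms on $U(\rho\nu)\otimes M^1/xM^1$. By \S\ref{ss:gl}, they vanish on the summands of $U(\rho\nu)\otimes\Lambda/x\Lambda$ where $x_1-x_2$ is noncompact.

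The space of all linear forms with this vanishing property has dimension at most $2v+2v$. But $m(\pi)=4v$ by Theorem \ref{disc}. So the bound is attained and all these forms are $s_2$-invariant. Contracting with the two lines of $U(\rho\nu)$, we obtain $3v$ independent invariant forms on $M^1/xM^1$. Hence $M^1/xM^1$ has dimension $3v$ and $s$ acts trivially on it. The first fact splits the sequence. The second shows that $s\Lambda\subset\Lambda+xM^1=\Lambda$. This proves (F4) and (c).

Now let $\rho^\sigma\not\cong\rho$, and suppose that the sign in (d) is $-1$. Consider the parameter $\phi_0\oplus(\rho\oplus\rho^\sigma)\boxtimes(S_1\oplus S_3)$. By \eqref{open}, the member with all new signs $+$ is a quotient of $\EE$. By Corollary \ref{pairs}, its sign twist would be distinguished. That twist has signs $-$ on the line of $\rho$ and $+$ on the line of $\rho^\sigma$, which contradicts Theorem \ref{disc}.
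\end{proof}

\subsection{Diagonalizing the functional equations}
Let $\rho$ be unitary and $\sigma$-invariant. On the piece $w=1$ for $\rr=(\rho\nu^z)$, the reflection $s$ acts by a matrix $(T_{ab}(z))$. Here $a$ runs over the lifts of $\rho$, $b$ runs over the lifts of $\rho^\vee$, and the \emph{entries} $T_{ab}(z)\in\mathrm{End}(U_0)$ are meromorphic in $z\in\C$. If instead $\rho$ is distinguished and not self-dual, then $s$ acts on the piece $w=s$ by an invertible operator $T_\rho$ on $U_0$. By Proposition \ref{mackey} and Lemma \ref{neutral}, all other simple reflections are scalar on $U_0$ at relevant pairs.

Decompose $U_0$ into indecomposable modules over the algebra generated by the $T_\rho$ and the values of all entries.

\begin{lemma}\label{diag}
Let $U'$ be an indecomposable summand. For each $\sigma$-invariant unitary $\rho$ there is a bijection $a\mapsto a^*$ such that, on $U'$, the entry $T_{aa^*}$ is generically invertible and the entry $T_{a,a^*\eta}$ is zero. At a critical point $z_0$, the entry $T_{aa^*}$ is $(z-z_0)^{d(a)}$ times a holomorphic invertible matrix, with $d(a)\in\{0,1\}$.
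\end{lemma}
\begin{proof}
Let $c(a,a';z-z')$ be the scalar by which $s_1$ acts on the labels $(a\nu^z,a'\nu^{z'})$. The relation $s_2s_1s_2s_1=s_1s_2s_1s_2$ gives, for entries $T=T_{ab}$ and $T'=T_{a'b'}$,
\begin{equation}\label{braid}
T'(z')T(z)=f(z,z')\,T(z)T'(z'),\qquad f=\frac{c(a,b';z+z')\,c(b',b;z-z')}{c(a',b;z+z')\,c(a,a';z-z')}.
\end{equation}
Likewise each $T_\rho$ commutes with $T(z)$ up to a scalar. So for generic $z$ all our operators preserve the Fitting decomposition of $T(z)$. Thus each entry is either nilpotent or generically invertible on $U'$. A nilpotent entry vanishes on an irreducible submodule, because its kernel is a submodule. The matrix $(T_{ab})$ is invertible, so some entry $T=T_{ab}$ for $\rho$ is invertible.

Let $T'=T_{a'b'}$ be an entry for the same $\rho$, where exactly one of $a=a'$ and $b=b'$ holds. By \S\ref{ss:gl}, $f$ has a zero or a pole along $z-z'=1$, so it depends on $z'$. The operator $T'(z')$ multiplies eigenvalues of $T(z)$ by $f(z,z')^{-1}$. These eigenvalues are nonzero and finite in number, so $T'=0$. This proves the first assertion.

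For two invertible operators, taking determinants in \eqref{braid} shows that $f$ is a root of unity. It is $1$ when $T'=T$, as one sees by setting $z'=z$. So the $T(z)$ commute and have meromorphic eigenvalues. The other operators change these eigenvalues only by constants. Since $U'$ is indecomposable, all eigenvalues of $T$ have the same order at $z_0$. Both $T(z)$ and $(z-z_0)T(z)^{-1}$ are holomorphic there, so this order is $0$ or $1$. Accordingly one of these two matrices has invertible determinant.
\end{proof}

\subsection{Two computations in rank two}
Fix $U'$ and let $\rho\cong\rho^\sigma\cong\rho^\vee$. Put $\delta=1$ if $\rho$ is distinguished and $\delta=0$ otherwise. Put $\kappa=1$ if $\rho$ is symplectic and $\kappa=0$ otherwise.

Suppose that $\kappa=1$. The discrete series in $\rho\nu^{1/2}\rtimes\pi_0$ has parameter $\phi_0\oplus\rho\boxtimes S_2$, with new sign $+$. By Theorem \ref{disc} and \eqref{lifts}, its multiplicity is $2v$ if $\delta=0$ and $0$ if $\delta=1$. Hence
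\begin{equation}\label{half}
d(a)=\delta\quad\text{for both lifts $a$.}
\end{equation}

\begin{lemma}\label{dual}
We have $a^*=a^\vee$.
\end{lemma}
\begin{proof}
Take $\rr=(\rho\nu^{1/2},\rho\nu^{1/2})$ and $g=s_2s_1s_2$. Since $g$ commutes with $\tau_{s_1}$, it commutes with $\Res$ on the line $x_1=x_2$. By Lemma \ref{res} and the proof of Lemma \ref{typeA}, $\Res$ maps a summand with unequal labels isomorphically onto $\Lambda_{s_1}$, both for $\rr$ and for $g\rr$. So we can compute the order of vanishing of $g$ along this line in two ways.

On $\Lambda_{s_1}$ the three simple roots are, in turn, complex with positive image, imaginary and critical, and complex with negative image. By (F3) and \S\ref{ss:gl}, the orders are $0$, $\delta$ and $\kappa$.

On the labels $(a,a\eta)$, each $s_2$ has order $\kappa\delta$ by \eqref{half}. The middle step has order $1$ if $a\neq(a\eta)^*$, that is, if $a^*=a$, and order $0$ otherwise.

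So $a^*=a$ if and only if $\delta+\kappa-2\kappa\delta=1$. By \eqref{lifts} this means that $a$ is self-dual.
\end{proof}

\begin{lemma}\label{one}
Suppose that $k_\rho=1$. There is a lift $b_\rho$, depending on $U'$, such that $d(b_\rho)=0$ and $d(b_\rho\eta)=1$. On $U'$, the operator $T_{aa}(0)$ is $+1$ for $a=b_\rho$ and $-1$ for $a=b_\rho\eta$.
\end{lemma}
\begin{proof}
The lifts are self-dual, so Lemmas \ref{res} and \ref{dual} show that the $T_{aa}(0)$ are involutions. Take $\rr=(\rho\nu,\rho)$ and $g=s_1s_2s_1$. This element commutes with $\Res$ on the line $x_2=0$. Call a vector of a lattice primitive if it is nonzero modulo $\mm$.

On $\Lambda_{s_2}$, the first step of $g$ has order $0$ and the last has order $1$, by (F3). The middle step is imaginary and critical. So $g$ maps a primitive vector to $x_1^j$ times a primitive vector, with $j\in\{1,2\}$.

On the labels $(a'\nu,a)$, the order of $g$ is $d(a')$ if $a'=a$ and $d(a')+2$ otherwise. Suppose that $T_{aa}(0)$ has the eigenvalue $-1$ on $U'$. The map $\Res$ identifies the $(-1)$-eigenspace with $\Lambda_{s_2}$, so both orders lie in $\{1,2\}$. Hence $d(a)=1$ and $d(a\eta)=0$.

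Thus the eigenvalue $-1$ occurs for at most one $a$ on each $U'$. By Lemma \ref{res}, its total multiplicity on $U(\rho)\otimes U_0$ is $\dim U_0$. So on each $U'$ one of the two involutions is $-1$ and the other is $+1$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{mackey} and Lemma \ref{neutral}, $\Ma$ is filtered. Its system of lattices is the direct sum of the systems attached to the summands $U'$. Fix $U'$.

Suppose that $\rho$ is $\sigma$-invariant but not self-dual, and that $a^*=a^\vee\eta$. Then we twist all labels on the line of $\rho^\vee$ by $\eta$, doing so for one line in each dual pair. This does not affect Lemma \ref{typeA}. By Lemmas \ref{diag} and \ref{dual}, $W$ now permutes the labels as in $\Xi$.

Conditions (c) and (d) hold by Lemma \ref{neutral}. Conditions (a) and (b) hold for $x_i-x_{i+1}$ by Lemma \ref{typeA}, and for $x_r$ with $k_\rho=1$ by Lemma \ref{one}. For $x_r$ with $k_\rho=1/2$, condition (a) is \eqref{half}. In (b) the label is then self-dual, so $\rho$ is not distinguished and Lemma \ref{res} gives the sign $+1$.

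Propositions \ref{recog} and \ref{galois} now give
\[\Ma\cong\EE^{\oplus v}\cong\Mg.\]
The theorem follows from \eqref{ext} and Proposition \ref{weights}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
A packet is generic if and only if its adjoint $L$-function is regular at $1$ \cite[Appendix B]{GI}, which means that its orbit is open. So (i) is \eqref{open}.

For (ii), distinct classes $\phi'$ with generic packets give distinct summands $G_\lambda\times^{G_{\lambda'}}V_{\lambda'}$ of $Y_\lambda$. Each maps into the closure of the orbit of $\phi$. Its contribution is therefore computed from the fibre $Z(\phi)/Z(\phi')$, as in \eqref{open}. The group $H^0$ of this fibre contains $\epsilon$ when $\epsilon$ is trivial on $Z(\phi')$.
\end{proof}

\subsection{Further discussion}
We illustrate the formula for $\Sp_4$ and $\lambda=\nu\oplus\mathbf 1^{\oplus3}\oplus\nu^{-1}$. Here $V_\lambda$ is a quadratic space $\C^3$ and $G_\lambda=\GL_1\times\SO_3$. There are four simple perverse sheaves. The open orbit carries $\PP_+$ and $\PP_-$, with the trivial and the nontrivial local system. The isotropic cone carries $\PP_c$, and the origin carries $\PP_0$.

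The variety $Y_\lambda$ has four components. Two are $\C^3$ and a point, and they contribute $\PP_+$ and $\PP_0$ for $i=0$. The other two consist of pairs $(l,N)$, where $l$ is a nonisotropic line and $N\in l$, respectively $N\in l^\perp$. Compactify them by allowing $l$ to be isotropic. Each then contributes $\PP_+$ and $\PP_0$ for $i=0$. For $i=1$, the first contributes $\PP_c$ and the second contributes $\PP_-$. We obtain
\[\begin{array}{c|cccc}
&\PP_+&\PP_-&\PP_c&\PP_0\\ \hline
\dim\Hom_H(\pi,\C)&3&0&0&3\\
\dim\Ext^1_H(\pi,\C)&0&1&1&0
\end{array}\]
and the higher groups vanish. The last two representations lie in nongeneric packets. The parameter of $\PP_c$ extends to $WD_F$, yet its representation is not distinguished. The parameter of $\PP_0$ has four classes of extensions, yet the multiplicity is three.

\end{document}
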